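\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clai}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fol}{\textnormal{F\o l}}
\newcommand{\eps}{\varepsilon}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\ulim}{\lim\nolimits_{\omega}}

\title{Groups with optimal isoperimetric profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the inequality of Coulhon and Saloff-Coste, the F\o lner function of a group is at least its growth function. We prove that an infinite finitely generated group for which the two functions are equivalent has a finite index subgroup mapping onto $\Z$. Nothing is assumed about the growth type or the shape of the F\o lner sets, and the theorem has a version for unimodular locally compact groups. When the F\o lner function is at most exponential, we also show that every subgroup of exponential growth is detected by an isometric action on a Euclidean space, and that centered random walks with finite first moment have trivial Poisson boundary.
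\end{abstract}

\maketitle

\section{Introduction}

We study the case of equality in the isoperimetric inequality of Coulhon and Saloff-Coste \cite{CSC}, and we show that it forces the group to act on a Euclidean space with unbounded orbits. Equality is known to hold for many solvable groups. Pittet proved it for polycyclic groups \cite{Pi}. Tessera \cite{Te} proved it for the groups of exponential growth in his class GES of geometrically elementary solvable groups, which is built from triangular groups over local fields. Further examples appear in \cite{Ja,KL}. Tessera asked for a converse: is every group whose isoperimetric profile is at least logarithmic in GES? Such a converse must extract algebraic structure from an estimate on volumes alone. We carry out this step, for the weakest of the $L^p$-profiles and for all growth types.

The closest earlier results concern F\o lner sets that lie in balls. For discrete groups with doubling volume, a virtual surjection onto $\Z$ is the main step of Gromov's theorem \cite{Gr}. Shalom \cite{Sh} deduced such a surjection from his property $H_{FD}$. Erschler and Ozawa \cite{EO} established $H_{FD}$ when the random walk is cautious, which covers groups with controlled F\o lner pairs \cite{EZ1}. The conditions on balls are compared with the volume condition used here in \cite{EZ2}. The proofs of $H_{FD}$ rely on the bound $O(r)$ for a cocycle on a ball of radius $r$. No such bound is available on a set of which we only know the volume.

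\subsection*{Notation and basic definitions}

Throughout, $G$ is a second countable, unimodular, locally compact group, generated by a compact symmetric neighborhood $S$ of the identity. The main case is that of a finitely generated group with the counting measure. We write $|A|$ for the Haar measure of $A$ and $|g|_S$ for the word length. The ball of radius $r$ about the identity is $B(r)$, and $V(r)=|B(r)|$. The group acts on functions and measures by left translations.

A Borel set $F$ with $0<|F|<\infty$ is \emph{$r$-F\o lner} if $|sF\triangle F|\leq |F|/r$ for all $s\in S$. In that case
\begin{equation}\label{eq:folner}
|gF\triangle F|\leq |g|_S\,|F|/r\qquad (g\in G).
\end{equation}
Let $\Fol(r)$ be the infimum of the measures of the $r$-F\o lner sets. We have $\int_G|gF\cap F|\,dg=|F|^2$, and the integrand is at least $|F|/2$ on $B(r)$. This gives the inequality of Coulhon and Saloff-Coste,
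\begin{equation}\label{eq:csc}
\Fol(r)\geq V(r)/2.
\end{equation}
We say that $G$ has \emph{optimal isoperimetry} if there is a constant $C$ such that $\Fol(r)\leq CV(Cr)$ for all integers $r\geq1$.

The $L^p$-isoperimetric profile $j_{G,p}(v)$ is the supremum of $\|f\|_p/\sup_{s\in S}\|sf-f\|_p$ over nonzero functions supported in sets of measure at most $v$. If $j_{G,p}(v)\succeq\log v$ for one $p\in[1,\infty)$, then $\Fol$ is at most exponential (Lemma~\ref{lem:profile}). A group of exponential growth with this property therefore has optimal isoperimetry.

A \emph{Euclidean action} is a continuous action by affine isometries on a finite-dimensional Euclidean space.

\subsection*{Main results}

\begin{ThmIntro}\label{thm:main}
If $G$ is noncompact and has optimal isoperimetry, then it has a Euclidean action with unbounded orbits. If in addition $G$ is totally disconnected, for instance discrete, then an open subgroup of finite index maps continuously onto $\Z$.
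\end{ThmIntro}

The theorem comes from the following improvement of \eqref{eq:csc}, which holds at every scale.

\begin{ThmIntro}\label{thm:ineq}
Suppose that every Euclidean action of $G$ has bounded orbits. For every integer $K\geq1$ and every $\eps>0$, there is a constant $C$ such that
$$V(Kr)\leq C\,|F|\left(\frac{|F|}{V(r)}\right)^{\eps}$$
for every integer $r\geq1$ and every $r$-F\o lner set $F$.
\end{ThmIntro}

\begin{CorIntro}\label{cor:simple}
Let $G$ be an infinite finitely generated group with no finite index subgroup mapping onto $\Z$. For example, $G$ may be simple, or torsion, or just infinite and not virtually abelian. Then its F\o lner function is not equivalent to its growth function. If $G$ has exponential growth, then $\frac1r\log\Fol(r)\to\infty$.
\end{CorIntro}

More can be said in the situation of Tessera's question. It is enough to assume the bound along a sequence of scales:
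\begin{equation}\label{eq:exp}
\liminf_{r\to\infty}\frac{\log\Fol(r)}{r}<\infty.
\end{equation}

\begin{ThmIntro}\label{thm:sub}
Let $G$ be finitely generated and satisfy \eqref{eq:exp}. Every finitely generated subgroup of exponential growth has unbounded orbits in some Euclidean action of the whole group $G$.

In particular, let $R$ be the common kernel of the Euclidean actions of $G$ that have no proper invariant affine subspace. The image of $G$ in each of them is virtually metabelian, and all finitely generated subgroups of $R$ have subexponential growth.
\end{ThmIntro}

When $G$ is elementary amenable, Chou's theorem \cite{Ch} then shows that $R$ is locally virtually nilpotent.

\subsection*{Application to random walks}

Let $\mu$ be a probability measure with finite first moment on a finitely generated group $G$. It is \emph{centered} if every homomorphism $G\to\R$ has mean zero. Symmetric measures are centered.

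\begin{ThmIntro}\label{thm:walk}
Let $G$ be finitely generated and satisfy \eqref{eq:exp}. Let $\mu$ be a centered probability measure with finite first moment whose support generates $G$. Then the Poisson boundary of $(G,\mu)$ is trivial.
\end{ThmIntro}

Kaimanovich \cite{Ka} proved results of this kind for polycyclic, Baumslag--Solitar and lamplighter groups. The lamplighter group also shows that centering is needed. For simple random walk, Peres and Zheng \cite{PZ} obtained the conclusion when the return probability is $\exp(-o(\sqrt n))$. An exponential F\o lner function, combined with Cheeger's inequalities, only gives the lower bound $\exp(-C\sqrt n)$.

\subsection*{Some remarks about the proof}

We translate a F\o lner set $F$ along a random path $(\gamma_j)$ of length $Kr$. Among the sets not much larger than $F$, we choose a set $Z$ that captures as much of these translates as possible. If the endpoint of the path can take many values, then $\gamma_jF$ must eventually leave $Z$.

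At a given time, a bounded number of points of $\gamma_jF\cap Z$ predict almost all the others, by a rule that is invariant under translations. This produces a test function that is close to $1$ on $\gamma_jF\cap Z$ and negligible outside a slight enlargement of $Z$. Invariance makes the test function almost periodic in the uniform norm. Uniformity is essential, because the boundary of $F$ is a vanishing fraction of $F$. The flux through this boundary is then approximated by a finite-dimensional cocycle, and $\gamma_jF$ can leave $Z$ only if such a cocycle is unbounded.

Several ingredients are borrowed. Obtaining finite-dimensional representations from invariant Hilbert--Schmidt operators is classical, and underlies Ozawa's proof of Gromov's theorem \cite{Oz}. F\o lner sets and the growth of cocycles are related in \cite{CTV}. The prediction step is akin to the halving argument in learning theory \cite{Li}, and to the sampling and iteration arguments of Croot and Sisask \cite{CS} and Sanders \cite{Sa}.

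\subsection*{Open problems}

We do not settle Tessera's question in its literal form. One obstacle is that a group of intermediate growth with subexponential F\o lner function is not known to be impossible; see \cite{BTY} for the related gap conjecture. The product of such a group with a lamplighter group would have logarithmic $L^1$-profile.

\begin{que}
In Theorem~\ref{thm:sub}, does a single Euclidean action detect all subgroups of exponential growth?
\end{que}

\begin{que}
Does $\log\Fol(r)=o(r^2)$ imply that simple random walk has trivial Poisson boundary?
\end{que}

\section{Organization of the paper}

\begin{itemize}
\item Section~\ref{sec:prelim} introduces driftless words and almost periodic test functions.
\item Section~\ref{sec:moving} contains the main technical result, Theorem~\ref{thm:tech}.
\item Section~\ref{sec:lc} deduces Theorems~\ref{thm:main} and \ref{thm:ineq} and Corollary~\ref{cor:simple}.
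\item Section~\ref{sec:walks} deduces Theorems~\ref{thm:sub} and \ref{thm:walk}.
\end{itemize}

\section{Preliminaries: almost periodicity at a given scale}\label{sec:prelim}

\subsection{From profiles to F\o lner sets}

We recall a standard fact.

\begin{lem}\label{lem:profile}
Let $1\leq p<\infty$ and $C=8p|S^2|/|S|$. If $j_{G,p}(v)>Cr$, then $\Fol(r)\leq v$.
\end{lem}

\begin{proof}
Let $f$ witness the hypothesis and put $u=|f|^p$. H\"older's inequality gives $\|gu-u\|_1\leq\frac{4p}{Cr}\|u\|_1$ for $g\in S^2$. By the co-area formula, some level set $F$ of $u$ satisfies
$$\int_{S^2}|gF\triangle F|\,dg\leq \frac{4p|S^2|}{Cr}|F|.$$
For $s\in S$, average the inequality $|sF\triangle F|\leq|s^{-1}gF\triangle F|+|gF\triangle F|$ over $g\in S$. This shows that $F$ is $r$-F\o lner.
\end{proof}

\subsection{Driftless words}

Fix a sequence of integers $r_n\to\infty$. A \emph{Euclidean cocycle} is the orbit map $c(g)=g\cdot0$ of a Euclidean action. It satisfies $c(gh)=c(g)+\pi(g)c(h)$, where $\pi$ is the linear part. Words are written in the alphabet $S$, and we use the same symbol for a word and for the element it spells.

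\begin{defn}
A sequence of words $(w_n)$ of lengths $O(r_n)$ is \emph{driftless} if the following holds. For every Euclidean cocycle $c$ and every $\eta>0$, there is $L$ such that, for all large $n$, the word $w_n$ can be cut into consecutive subwords $u_1,\dots,u_m$ of length at most $L$ with
$$\sum_i\|c(u_i)\|\leq\eta r_n.$$
A sequence of Borel sets $(E_n)$ of positive measure is \emph{driftless} if, for some integer $K$, one can spell each $g\in E_n$ by a word $w_n(g)$ of length $Kr_n$, depending measurably on $g$, so that $(w_n(g_n))$ is driftless for every choice of $g_n\in E_n$.
\end{defn}

Shorter words can be padded with the letter $e$. Subwords of a driftless sequence form a driftless sequence, since only the two end pieces of the cutting are affected. If all letters lie in a subgroup on which every Euclidean cocycle of $G$ is bounded, then the sequence is driftless: cut it into pieces of a large fixed length.

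\subsection{Almost periodic sequences of functions}

Fix a nonprincipal ultrafilter $\omega$ on the integers. The phrase ``for most $n$'' refers to $\omega$, and objects need only be defined for most $n$. We often omit the index $n$. If each of the statements $P_1,P_2,\dots$ holds for most $n$, there are integers $i_n$ with $\ulim i_n=\infty$ such that $P_1,\dots,P_{i_n}$ hold at $n$. We call this a \emph{diagonal choice}.

Let $\mathcal G$ be the group of sequences $(h_n)$ in $G$ with $\ulim|h_n|_S/r_n=0$. It contains $G$ as the constant sequences. Let $F_n$ be $r_n$-F\o lner, and let $\nu_n$ be the uniform probability measure on $F_n$. We compute $L^1$ and $L^2$ norms on $G^k$ with the Haar measure divided by $|F_n|^k$. The group $\mathcal G$ acts isometrically on two seminormed spaces:
\begin{itemize}
\item the space $\mathcal H$ of bounded sequences in $L^2(G)$, with seminorm $\ulim\|f_n\|_2$;
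\item the space $\mathcal B$ of uniformly bounded sequences of real Borel functions on $G$, with seminorm $\ulim\|\Phi_n\|_\infty$, where $\|\cdot\|_\infty$ is the supremum norm.
\end{itemize}
An element of either space is \emph{almost periodic} if its $\mathcal G$-orbit is totally bounded. The almost periodic elements form a closed subspace. In $\mathcal B$ the notion does not depend on $(F_n)$.

An \emph{invariant kernel} is a sequence of Borel functions $\kappa:G^k\times G\to[0,1]$, with $k$ fixed, such that $\kappa(g\x,gz)=\kappa(\x,z)$ for all $g\in G$. It defines operators
$$T_\kappa f(z)=\frac1{|F|^k}\int_{G^k}\kappa(\x,z)f(\x)\,d\x,$$
which commute with left translations.

\begin{lem}\label{lem:ap}
Let $\kappa$ be an invariant kernel, and let $f$ be a sequence of functions $G\to[0,1]$ supported in $F$.
\begin{itemize}
\item[(a)] The sequence $1_F\,T_\kappa(f^{\otimes k})$ is almost periodic in $\mathcal H$.
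\item[(b)] If $f$ is almost periodic in $\mathcal H$, then $T_\kappa(f^{\otimes k})$ is almost periodic in $\mathcal B$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The operator $T=1_F\,T_\kappa\,1_{F^k}$ has Hilbert--Schmidt norm at most $1$. So for each $q$ it lies within $q^{-1/2}$, in operator norm, of a contraction of rank at most $q$. Expanding in an orthonormal basis of the range and taking $\omega$-limits of the $q$ coefficients, we see that $T$ maps bounded sets of sequences to totally bounded subsets of $\mathcal H$.

The operator $hTh^{-1}$ is obtained by replacing the cutoff $F$ by $hF$. By \eqref{eq:folner}, $\|hTh^{-1}-T\|_{HS}^2\leq(k+1)|h|_S/r$. Hence $hT(f^{\otimes k})$ and $T((hf)^{\otimes k})$ are at distance zero in $\mathcal H$ for all $h\in\mathcal G$. This proves (a).

(b) The function $hf-h'f$ is supported in a set of measure at most $2|F|$. Therefore
$$\|hT_\kappa(f^{\otimes k})-h'T_\kappa(f^{\otimes k})\|_\infty\leq k\|hf-h'f\|_1\leq k\sqrt2\,\|hf-h'f\|_2.\qedhere$$
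\end{proof}

\subsection{The flux of an almost periodic function}

For a measure $\sigma$ we write $\sigma(\Phi)=\int\Phi\,d\sigma$, and $\|\sigma\|$ is the total variation norm.

\begin{prop}\label{prop:flux}
Let $\Phi\in\mathcal B$ be almost periodic, and let $w$ be a driftless sequence of words. Let $w^s$ be the prefix of $w$ of length $\lfloor sr\rfloor$, or $w$ itself if it is shorter. Then
$$\ulim\,\bigl|(w^s\nu)(\Phi)-\nu(\Phi)\bigr|=o(s)\qquad\text{as }s\to0.$$
\end{prop}

\begin{proof}
Let $\varphi=1_S/|S|$ and $\tilde\nu=\varphi*\nu$. Since $\|\tilde\nu-\nu\|\leq1/r$, we may replace $\nu$ by $\tilde\nu$ in the statement. The signed measures
$$b_n(g)=r(g\tilde\nu-\tilde\nu)$$
satisfy $b_n(gg')=b_n(g)+gb_n(g')$ and $\|b_n(g)\|\leq3|g|_S$. For $g\in S$ we have $b_n(g)=r\int(g\varphi-\varphi)(u)\,(u\nu-\nu)\,du$, so $\|b_n(g)\|\leq2\int|g\varphi-\varphi|$. Thus the maps $b_n$ are equicontinuous.

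Let $X$ be the completion of the orbit $\mathcal G\Phi$, a compact metric space. The closure $U$ of the image of $\mathcal G$ in the isometry group of $X$ is compact and acts transitively. The formula $b(g)(\Psi)=\ulim b_n(g)(\Psi_n)$ defines a continuous cocycle $b:G\to C(X)$.

Fix $\eta>0$. By the Peter--Weyl theorem, there is a finite rank operator $P$ on $C(X)$ that commutes with $U$ and moves each point of the compact set $b(S)$ by at most $\eta$. Indeed, convolution by a suitable real combination of characters of $U$ will do; it has finite rank because $X$ is homogeneous. Then $c=Pb$ is a continuous cocycle, and
$$\|b(g)\|_\infty\leq\|c(g)\|_\infty+\eta|g|_S.$$
The span of $c(G)$ is finite-dimensional and $G$-invariant. The action on it preserves the scalar product of $L^2(X)$, and is continuous because $gc(h)=c(gh)-c(g)$. So $c$ is a Euclidean cocycle.

Choose an $\eta$-dense subset $\Phi^1,\dots,\Phi^q$ of $\mathcal G\Phi$. There is $\delta>0$ such that, for most $n$,
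\begin{equation}\label{eq:net}
\min_i\|h\Phi_n-\Phi^i_n\|_\infty\leq2\eta\qquad\text{for all }h\in B(\delta r_n).
\end{equation}
Otherwise the shortest elements $h_n$ violating the inequality would define an element $h\in\mathcal G$, and $h\Phi$ would be at distance at least $2\eta$ from every $\Phi^i$.

Let $s<\delta$. Cut $w^s$ into nonempty words $u_1,\dots,u_m$, of lengths $l_i\leq L$, so that $\sum\|c(u_i)\|_\infty\leq\eta sr$. By equicontinuity, for most $n$ we have $|b_n(g)(\Phi_n^i)|\leq\|b(g)\|_\infty+\eta$ for all $g\in B(L)$ and $i\leq q$. Put $h_i=u_1\cdots u_{i-1}$. By \eqref{eq:net},
$$|b_n(u_i)(h_i^{-1}\Phi_n)|\leq\|b(u_i)\|_\infty+\eta+6\eta l_i\leq\|c(u_i)\|_\infty+8\eta l_i.$$
The cocycle identity gives $b_n(w^s)(\Phi_n)=\sum_ib_n(u_i)(h_i^{-1}\Phi_n)$, which is at most $9\eta sr$ in absolute value. As $\eta$ was arbitrary, the proposition follows.
\end{proof}

\section{Moving a F\o lner set along a driftless path}\label{sec:moving}

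\begin{thm}\label{thm:tech}
Let $r_n\to\infty$ and $D_n\to\infty$. Let $F_n$ be $r_n$-F\o lner sets such that
$$|F_n|\leq e^{C_0D_n}V(r_n)$$
for some constant $C_0$. Then every driftless sequence of sets $(E_n)$ satisfies
$$\limsup_{n\to\infty}\frac1{D_n}\log\frac{|E_n|}{|F_n|}\leq0.$$
\end{thm}

The proof occupies this section. Assume that the conclusion fails. After passing to a subsequence, we have $|E|\geq e^{\alpha D}|F|$ for some $\alpha>0$ and all $n$. Let $K$ and $w(g)$ be as in the definition of driftless sets, and put $N=Kr$.

\subsection{A small set that captures the most}

Choose independently a uniform element $u\in B(r)$ and a uniform element $g\in E$. For $0\leq j\leq N$, let $\gamma_j$ be the product of $u$ and the first $j$ letters of $w(g)$. To the path $\gamma$ we attach the measure
$$\beta_\gamma(Y)=\frac1{|F|}\Bigl(|\gamma_0F\cap Y|+\sum_{j<N}|(\gamma_{j+1}F\setminus\gamma_jF)\cap Y|\Bigr).$$
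Its total mass is at most $K+1$, and $\gamma_j\nu\leq\beta_\gamma$ for all $j$. Let $\beta=\E\beta_\gamma$. For $\eps>0$ set
$$M(\eps)=\ulim\Bigl(\sup\{\beta(Y):|Y|\leq e^{\eps D}|F|\}\Bigr),\qquad M_0=\inf_{\eps>0}M(\eps).$$
A diagonal choice gives Borel sets $Z$ such that
\begin{equation}\label{eq:Z}
\ulim\frac1D\log\frac{|Z|}{|F|}=0,\qquad\ulim\beta(Z)\geq M_0.
\end{equation}
Replacing $Z$ by $Z\cup F$, we assume that $Z\supset F$.

\subsection{Prediction kernels}

For a tuple $\x=(x_1,\dots,x_k)$ of any length $k\geq1$, put
$$\Lambda(\x)=|\{h\in G: hx_1,\dots,hx_k\in Z\}|.$$
By unimodularity, $\Lambda$ is invariant under left translations and is at most $|Z|$. Moreover $\int_G\Lambda(\x,z)\,dz=|Z|\Lambda(\x)$. Define an invariant kernel by
$$\kappa_\eps(\x,z)=\begin{cases}1&\text{if }\Lambda(\x,z)>e^{-\eps D}\Lambda(\x),\\0&\text{otherwise.}\end{cases}$$
Markov's inequality gives $\int_G\kappa_\eps(\x,z)\,dz\leq e^{\eps D}|Z|$. Hence, with $q=|Z|/|F|$, the function
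$$\Psi_{k,\eps}(z)=\frac1{|F|^k}\int_{Z^k}\kappa_\eps(\y,z)\,d\y$$
has integral at most $q^{k+1}e^{\eps D}|F|$.

By \eqref{eq:Z} and a diagonal choice, there are integers $k_n$ with $\ulim k_n=\infty$ and $\ulim D^{-1}\log(k_n^2q^{k_n+1})=0$. Let
$$Z_\eps=Z\cup\bigcup_{k\leq k_n}\{z:\Psi_{k,\eps}(z)\geq1/k_n\}.$$
These sets do not depend on the path. For most $n$,
$$|Z_\eps|\leq|Z|+k_n^2q^{k_n+1}e^{\eps D}|F|\leq e^{2\eps D}|F|.$$
Consequently
\begin{equation}\label{eq:gain}
\ulim\beta(Z_\eps\setminus Z)\leq M(2\eps)-M_0,
\end{equation}
and the right side tends to $0$ with $\eps$.

\subsection{Choice of a path}

We select a path using three averages.

First, for fixed $u$ and $x$, the probability that $ugx\in Z$ is at most $|Z|/|E|$. So $\E[(\gamma_N\nu)(Z)]\leq|Z|/|E|$, and this has $\omega$-limit $0$.

Second, define
$$p_k(j)=\nu^{\otimes k}\{\x:\ \gamma_j\x\in Z^k,\ \Lambda(\x)\leq e^{-D}V(r)\},\qquad p(j)=\sum_{k\geq1}2^{-k}p_k(j).$$
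For fixed $g$ and $\x$, the probability over $u$ that $\gamma_j\x\in Z^k$ is at most $\Lambda(\x)/V(r)$. Thus $\E p_k(j)\leq e^{-D}$. The mean $\bar p$ of $p(j)$ over $0\leq j<N$ therefore satisfies $\E\bar p\leq e^{-D}$.

Third, by \eqref{eq:gain} and a diagonal choice, there are numbers $\eps_i>0$ and integers $i_n$ with $\ulim i_n=\infty$ such that $\beta(Z_{\eps_i}\setminus Z)\leq4^{-i}/10$ for $1\leq i\leq i_n$.

It follows that, for most $n$, the random variable
$$(\gamma_N\nu)(Z)+e^{D/2}\bar p+\sum_{i=1}^{i_n}2^i\beta_\gamma(Z_{\eps_i}\setminus Z)$$
has mean less than $1/5$. From now on we fix a path for which it is at most $1/5$. Since $\gamma_0\in B(r)$ and $F\subset Z$, this path has the following properties.
\begin{itemize}
\item[(i)] $(\gamma_0\nu)(Z)\geq1/2$ and $(\gamma_N\nu)(Z)\leq1/5$.
\item[(ii)] $\ulim\beta_\gamma(Z_{\eps_i}\setminus Z)\leq2^{-i}$ for every $i$.
\item[(iii)] At most $e^{-D/4}N$ times $j<N$ satisfy $p(j)>e^{-D/4}$.
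\end{itemize}

\subsection{Test functions}

Fix $t\in[0,K)$. By (iii), we can choose times $j=j_n$ with $\ulim j/r=t$ and $p(j)\leq e^{-D/4}$. Put
$$A=F\cap\gamma_j^{-1}Z.$$

\begin{clai}\label{cl:test}
For every $i$, there is an almost periodic $\Phi\in\mathcal B$ with values in $[0,1]$ such that
\begin{equation}\label{eq:test}
\ulim\int_A(1-\Phi)\,d\nu=0,\qquad\ulim\Bigl(\sup\{\Phi(z):\gamma_jz\notin Z_{\eps_i}\}\Bigr)=0.
\end{equation}
\end{clai}

\begin{proof}
If $\ulim\nu(A)=0$, take $\Phi=0$. Assume that $\ulim\nu(A)>0$. Call a number $a\geq0$ \emph{attained} if, for some $k\geq1$,
\begin{equation}\label{eq:attained}
\ulim\nu^{\otimes k}\{\x\in A^k:\Lambda(\x)\leq e^{-aD}|Z|\}>0.
\end{equation}
The number $0$ is attained. If $a>C_0+1$, then $e^{-aD}|Z|\leq e^{-D}V(r)$ for most $n$, and the measure in \eqref{eq:attained} is at most $p_k(j)\leq2^ke^{-D/4}$. So the attained numbers are bounded.

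Write $\eps=\eps_i$. We can therefore choose an attained number $a$ such that $a+\eps$ is not attained. Take $k$ as in \eqref{eq:attained}, and put
$$I=\{\x\in G^k:\Lambda(\x)\leq e^{-aD}|Z|\},\qquad\tau=\nu^{\otimes k}(A^k\cap I).$$
The set $I$ is invariant under left translations, and $\ulim\tau>0$. With the invariant kernel $\kappa(\x,z)=1_I(\x)\kappa_\eps(\x,z)$, define
$$\Phi^{(i)}(z)=\frac1\tau T_\kappa(1_A^{\otimes k})(z)=\frac1\tau\int_{A^k\cap I}\kappa_\eps(\x,z)\,d\nu^{\otimes k}(\x).$$
This function takes values in $[0,1]$.

If $\x\in I$ and $\kappa_\eps(\x,z)=0$, then $\Lambda(\x,z)\leq e^{-(a+\eps)D}|Z|$. Since $a+\eps$ is not attained, the measure of the set of such pairs in $A^{k+1}$ has $\omega$-limit $0$. This proves the first half of \eqref{eq:test}. Since $\kappa_\eps$ is invariant and $\gamma_jA\subset Z$, we also have
$$\Phi^{(i)}(z)\leq\tau^{-1}\Psi_{k,\eps}(\gamma_jz).$$
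For most $n$, the right side is less than $1/(\tau k_n)$ whenever $\gamma_jz\notin Z_\eps$. This proves the second half.

It remains to prove almost periodicity. By \eqref{eq:test} and (ii),
$$\ulim\|1_F\Phi^{(i)}-1_A\|_2^2\leq\ulim(\gamma_j\nu)(Z_{\eps_i}\setminus Z)\leq2^{-i}.$$
Each $1_F\Phi^{(i)}$ is almost periodic in $\mathcal H$ by Lemma~\ref{lem:ap}(a). Letting $i\to\infty$, we find that $1_A$ is almost periodic in $\mathcal H$. By Lemma~\ref{lem:ap}(b), each $\Phi^{(i)}$ is then almost periodic in $\mathcal B$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:tech}}

Fix $i$. For $t\in[0,K]$, set
$$\theta(t)=\ulim(\gamma_{\lfloor tr\rfloor}\nu)(Z),\qquad\zeta(t)=\ulim\frac1{|F|}\sum_{l<\lfloor tr\rfloor}|(\gamma_{l+1}F\setminus\gamma_lF)\cap(Z_{\eps_i}\setminus Z)|.$$
By \eqref{eq:folner}, both functions are Lipschitz, and they do not change if $\lfloor tr\rfloor$ is modified by $o(r)$.

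Fix $t<K$, and let $j$, $A$ and $\Phi$ be as in Claim~\ref{cl:test}. For small $s>0$, put
$$h=\gamma_j^{-1}\gamma_{j+\lfloor sr\rfloor},\qquad F^+=hF\setminus F,\qquad F^-=F\setminus hF.$$
Then
$$\theta(t+s)-\theta(t)=\ulim\frac{|\gamma_jF^+\cap Z|-|F^-\cap A|}{|F|}.$$
On the other hand, \eqref{eq:test} gives
$$\ulim\bigl((h\nu)(\Phi)-\nu(\Phi)\bigr)\leq\ulim\frac{|\gamma_jF^+\cap Z_{\eps_i}|-|F^-\cap A|}{|F|}.$$
The left side is $o(s)$ by Proposition~\ref{prop:flux}, applied to the part of the word that follows time $j$. The set $\gamma_jF^+$ is covered by the sets $\gamma_{l+1}F\setminus\gamma_lF$ with $j\leq l<j+\lfloor sr\rfloor$. Comparing the two displays, we obtain
$$\theta(t+s)-\theta(t)+\zeta(t+s)-\zeta(t)\geq-o(s).$$
So the Lipschitz function $\theta+\zeta$ has nonnegative derivative wherever it is differentiable, and hence is nondecreasing. By (i) and (ii),
$$\frac12\leq\theta(0)\leq\theta(K)+\zeta(K)\leq\frac15+2^{-i}.$$
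This is false for $i=2$, and the theorem is proved.\qed

\section{Application to locally compact groups}\label{sec:lc}

\subsection{The improved inequality}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Suppose that the statement fails for $K$ and $\eps$. Then there are $r_n$-F\o lner sets $F_n$ with
$$V(Kr_n)>n\,|F_n|\bigl(|F_n|/V(r_n)\bigr)^\eps.$$
Put $D_n=\log(V(Kr_n)/|F_n|)$. By \eqref{eq:csc}, both $D_n$ and $r_n$ tend to infinity. Moreover $|F_n|\leq e^{D_n/\eps}V(r_n)$.

The product map from words of length $Kr_n$ onto $B(Kr_n)$ is a continuous surjection of compact metrizable spaces, so it has a Borel section. All Euclidean cocycles are bounded, so the sets $E_n=B(Kr_n)$ are driftless. But $D_n^{-1}\log(|E_n|/|F_n|)=1$, contrary to Theorem~\ref{thm:tech}.
\end{proof}

\subsection{The doubling case}

For discrete groups the next lemma follows from Gromov's theorem. We give a direct proof from Section~\ref{sec:prelim}.

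\begin{lem}\label{lem:doubling}
Suppose that $G$ is noncompact and that $V(2R)\leq CV(R)$ for all integers $R\geq1$. Then $G$ has a Euclidean action with unbounded orbits.
\end{lem}

\begin{proof}
We may take $C$ to be an integer. For each $R$ there is an integer $\rho\in[R,2R)$ with $V(\rho+1)-V(\rho)\leq CV(\rho)/R$. The ball $B(\rho)$ is then $\frac R{2C}$-F\o lner. Taking $r_n=n$ and $R=2Cn$, we get $n$-F\o lner balls $F$ and $F'$ with radii in $[R,2R)$ and $[13R,26R)$.

Let $Tf=(f*1_F)/|F'|$. This is the operator of the invariant kernel $1_F(x^{-1}z)$, normalized with respect to $F'$. Put $\Phi=T^2 1_F$, which is supported in $B(6R)$. On $B(R/2)$ we have $\Phi\geq(V(R/2)/|F'|)^2$. Hence $\ulim\nu(\Phi)>0$, where $\nu$ is uniform on $F$.

If $|g_n|_S\leq9R$, then $1_{g^{-1}F}$ and $T1_{g^{-1}F}$ are supported in $F'$. Applying the two parts of Lemma~\ref{lem:ap} in turn with the F\o lner sets $F'$, we see that $g^{-1}\Phi=T^21_{g^{-1}F}$ is almost periodic in $\mathcal B$.

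Let $(\gamma_j)$ be a geodesic of length $9R$ from the identity. Suppose that all Euclidean cocycles are bounded. By Proposition~\ref{prop:flux}, the Lipschitz function $t\mapsto\ulim(\gamma_{\lfloor tn\rfloor}\nu)(\Phi)$ has right derivative $0$ everywhere, so it is constant. But it is positive at $t=0$, and it vanishes at the other end because $\gamma_{9R}F$ does not meet $B(6R)$.
\end{proof}

\subsection{Groups with optimal isoperimetry}

We use the following observation, as in \cite{Sh}.

\begin{lem}\label{lem:tits}
If $G$ is amenable and totally disconnected, and has a Euclidean action with unbounded orbits, then an open subgroup of finite index maps continuously onto $\Z$.
\end{lem}

\begin{proof}
The action has open kernel, because Lie groups have no small subgroups. Its image is an infinite, finitely generated, amenable linear group, so it is virtually solvable by the Tits alternative \cite{Ti}. In a solvable subgroup of finite index, the last term of the derived series that has finite index is finitely generated and has infinite abelianization.
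\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $C\geq2$ such that $\Fol(r)<CV(Cr)$ for all $r\geq 1$. Suppose that every Euclidean action has bounded orbits. Theorem~\ref{thm:ineq}, with $K=C^2$ and $\eps=1/2$, gives a constant $C'$ such that
$$\frac{V(C^2r)}{V(Cr)}\leq C'\left(\frac{V(Cr)}{V(r)}\right)^{1/2}.$$
By induction, the ratios $V(C^{i+1})/V(C^i)$ are bounded. So $V$ is doubling, and Lemma~\ref{lem:doubling} gives a contradiction. The group is amenable because it has $r$-F\o lner sets for all $r$, so the second assertion follows from Lemma~\ref{lem:tits}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
The first assertion is contained in Theorem~\ref{thm:main}. For the second we may assume that $G$ is amenable, since otherwise $\Fol(r)=\infty$ for large $r$. By Lemma~\ref{lem:tits}, Theorem~\ref{thm:ineq} applies. With $\eps=1$ it gives $\Fol(r)^2\geq V(Kr)/C_K$ for every $K$.
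\end{proof}

\section{Subgroups and random walks}\label{sec:walks}

In this section $G$ is finitely generated and satisfies \eqref{eq:exp}. This condition does not depend on $S$, and it implies that $G$ is amenable. Choose $r_n\to\infty$ and $r_n$-F\o lner sets with $|F_n|\leq e^{C_0r_n}$. Theorem~\ref{thm:tech}, with $D_n=r_n$, shows that
\begin{equation}\label{eq:bound}
\limsup_{n\to\infty}\frac{\log|E_n|}{r_n}\leq C_0
\end{equation}
for every driftless sequence $(E_n)$. The bound does not depend on the constant $K$ that controls the length of the words.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Let $H$ be a subgroup with a finite symmetric generating set $T$ containing $e$. Suppose that $H$ has bounded orbits in every Euclidean action of $G$. We may choose $S$ to contain $T$. For each $K$, the sets $E_n=T^{Kr_n}$ are driftless. By \eqref{eq:bound}, $\lim_m\frac1m\log|T^m|\leq C_0/K$. So $H$ has subexponential growth.

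Every Euclidean action has a minimal invariant affine subspace, and $R$ fixes it pointwise. The previous paragraph therefore applies to all finitely generated subgroups of $R$. Finally, the linear part of a Euclidean action has virtually solvable image by the Tits alternative. This image has compact closure, so it is virtually abelian. The kernel of the linear part acts by translations, so the image of $G$ is virtually metabelian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Let $W_m=\xi_1\cdots\xi_m$ be the random walk. The measure $\mu$ has finite entropy. By \cite{De,KV}, $-\frac1m\log\mu^{*m}(W_m)$ converges almost surely to a constant $h$, and the Poisson boundary is trivial if and only if $h=0$.

We first check that $\E\|c(W_m)\|=o(m)$ for every Euclidean cocycle $c$. Let $\pi$ be its linear part. The vectors fixed by the contraction $\pi(\mu)$ are the $G$-invariant ones, and their orthogonal complement is the range of $1-\pi(\mu)$. The projection of $c$ to the invariant vectors is a homomorphism, so it has mean zero. Hence $\int c\,d\mu=v-\pi(\mu)v$ for some $v$. The cocycle $c'(g)=c(g)+\pi(g)v-v$ has mean zero and differs from $c$ by a bounded function. Moreover
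$$c'(W_m)=\sum_{l\leq m}\pi(W_{l-1})c'(\xi_l).$$
Split the function $c'$ into a bounded part of mean zero and a part that is small in $L^1(\mu)$. The first part contributes orthogonal terms to the sum, hence $O(\sqrt m)$. The estimate follows.

The following countably many quantities converge almost surely as $m\to\infty$:
\begin{itemize}
\item $-\frac1m\log\mu^{*m}(W_m)$;
\item $\frac1m\sum_{l\leq m}|\xi_l|_S$;
\item for each $d\geq1$ and each element of $G^d$, its frequency among the first $\lfloor m/d\rfloor$ consecutive blocks of $d$ increments.
\end{itemize}
By Egorov's theorem, each of them converges uniformly on a common event $\Omega_0$ of probability at least $1/2$.

Fix an integer $K$ and put $m=Kr_n$. Let $E_n$ be the set of values of $W_m$ on $\Omega_0$. Then $|E_n|\geq e^{hm-o(m)}$. For $g\in E_n$, choose a trajectory in $\Omega_0$ with $W_m=g$, and spell each increment by a geodesic word. This gives a word of length $O(m)$.

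We claim that these words are driftless. Given $c$ and $\eta>0$, choose $d$ with $\E\|c(W_d)\|\leq\eta d$. Then choose a finite set $Q\subset G^d$ such that
$$\E\Bigl[(|\xi_1|_S+\dots+|\xi_d|_S)\,1_{(\xi_1,\dots,\xi_d)\notin Q}\Bigr]\leq\eta d.$$
Keep each block that lies in $Q$ as one piece, and cut the rest of the word into single letters. For large $n$, uniformly on $\Omega_0$, the blocks in $Q$ contribute at most $2\eta m$ to $\sum\|c(u_i)\|$, and at most $2\eta m$ letters remain. So the sum is at most $2\eta Kr_n(1+\max_{s\in S}\|c(s)\|)$. This proves the claim.

By \eqref{eq:bound}, $hK\leq C_0$. Since $K$ is arbitrary, $h=0$.
\end{proof}

\end{document}
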